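\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{dst}{Double Suspension Theorem}
\newtheorem*{clearing}{Clearing Proposition}
\newtheorem*{advancing}{Advancing Lemma}
\newtheorem*{claim}{Claim}
\renewcommand{\thepart}{\Roman{part}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A short proof of the Double Suspension Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of two theorems of Edwards and Cannon:
\begin{enumerate}
\item[I.] the double suspension of every homology $n$-sphere is an $(n+2)$-sphere;
\item[II.] a manifold of dimension at least $4$ with a cell-like set collapsed to a point becomes a manifold after multiplication by a line.
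\end{enumerate}
The first follows from the second in the usual way, because homology spheres bound contractible manifolds. The second is proved by a finite induction in piecewise linear topology, followed by one application of Baire's theorem.
\end{abstract}

\maketitle

\section*{Introduction}

If a closed manifold $H^n$ is not simply connected, its suspension is not a manifold when $n\geq2$. Can a second suspension remove the singularity? Duality requires $H$ to be a \emph{homology sphere}, that is, a closed topological manifold with the integral homology of $S^n$. Nothing more is required.

\begin{dst}
For every homology $n$-sphere $H$, the space $\Sigma^2H$ is homeomorphic to $S^{n+2}$.
\end{dst}

Edwards \cite{Ed1} proved this first for Mazur's homology $3$-sphere, then for all boundaries of contractible manifolds, and he showed that three suspensions always suffice. Cannon \cite{Ca} completed the theorem. Today it is usually deduced by exhibiting $\Sigma^2H$ as a cell-like image of a manifold and applying Edwards' cell-like approximation theorem \cite{Ed2,Ed3,Da}. The details of that theorem in dimension $5$ are in \cite{DH}.

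We also start from a cell-like map, the one provided by a contractible manifold bounded by $H$. Such a manifold exists by work of Kervaire and Freedman, and we quote this. (For $n=3$ the original proofs, which came before Freedman's theorem, had to build a different map.) The problem is then to shrink the point-inverses. This problem is fully present for Mazur's sphere, where the contractible manifold is explicit, and it is the part of the proof that we simplify.

The shrinking in \cite{Ed1} uses a construction of \v{S}tan'ko together with ramified, spun Bing decompositions. The shrinking in \cite{Ed2,Da} uses embedding dimension, taming theory, amalgamation into null sequences, and several nested limits. We need none of these. Our tools are general position, the cellularity criterion, engulfing of $1$-dimensional polyhedra, and two elementary PL moves. Dimension $5$ needs no separate treatment.

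The plan of the argument is borrowed. Making small those point-inverses that meet a given polyhedron, by induction on its dimension, is the scheme of the $a$-Shrinking Lemma in \cite{Ed2}, which is the closest earlier work. The special role of dimension $2$ is Cannon's insight \cite{Ca}. The codimension two spines and the Baire form of Bing's criterion \cite{Bi1} are as in \cite{Ed1}. Shrinking by many short steps goes back to Bing \cite{Bi2}, and the use of dual skeleta to Stallings \cite{St}. What I have not found elsewhere is the way the induction is started in Part II and continued in Part III.

The contents are as follows.

\medskip\noindent\textsc{Prologue:} \emph{Definitions, quoted results, and two elementary moves.}

\medskip\noindent\textsc{Part I:} \emph{The double suspension is a sphere if polyhedra can be cleared.}

To clear a polyhedron is to arrange that only small point-inverses meet it.

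\medskip\noindent\textsc{Part II:} \emph{Polyhedra of dimension two can be cleared.}

The extra coordinate lets us slide a point-inverse away from the polyhedron, except along finitely many arcs. The arcs are then engulfed.

\medskip\noindent\textsc{Part III:} \emph{Polyhedra of every positive codimension can be cleared.}

Large point-inverses are pushed a short distance, those of medium size are held fixed, and small ones cannot grow enough to matter.

\part*{Prologue: Definitions, quoted results, and two elementary moves}

\section{Definitions and notation}

A compact set $X$ in the interior of a manifold is \emph{cell-like} if it is null-homotopic in each of its neighborhoods. Then $X$ is connected, and each neighborhood $U$ contains a connected open neighborhood $U'$ that is null-homotopic in $U$. In ambient dimension at least $2$, Alexander duality shows that $X$ separates none of its connected open neighborhoods. We write $V/X$ for $V$ with $X$ identified to a point $*$, and $S^1$ for $\R/\Z$. Basic PL topology, including general position and the PL annulus theorem, is used as in \cite{RS}.

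\section{Quoted results}

Results (A)--(C) serve only to set up the problem and to name the resulting manifold.

\begin{itemize}
\item[(A)] \emph{Every homology $n$-sphere, $n\geq3$, bounds a compact contractible topological manifold.} For $n\geq5$ see \cite{Ke}, with \cite[Essay IV]{KS} to supply a PL structure. For $n=3$ see \cite[Theorem 1.4$'$]{Fr}. For $n=4$, the plus construction \cite[\S11.1]{FQ} gives a simply connected homology cobordism to a homotopy $4$-sphere, which is $S^4$ by \cite{Fr} and can be capped off.

\item[(B)] \emph{A manifold without boundary of dimension at least $5$ has a PL structure if its Kirby--Siebenmann class in $H^4(\,\cdot\,;\Z/2)$ vanishes} \cite[Essay IV]{KS}. \emph{Every connected noncompact $4$-manifold has a PL structure} \cite[\S8.2]{FQ}. Thus a cell-like set in a manifold of dimension at least $4$ has a PL neighborhood: take a connected open neighborhood that is null-homotopic in the manifold.

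\item[(C)] \emph{A closed manifold that is a suspension is a sphere} \cite{Br1,Br2}.

\item[(D)] (Cellularity criterion.) \emph{Let $X$ be cell-like in a PL manifold without boundary of dimension at least $5$. Suppose that each neighborhood $Q$ of $X$ contains a neighborhood $Q'$ such that every loop in $Q'-X$ contracts in $Q-X$. Then $X$ has arbitrarily small PL ball neighborhoods.} See \cite[Theorem 1]{Mc} and \cite[Theorem 3.2.3]{DV}; open cells in these dimensions are PL standard by \cite{St}.

\item[(E)] (Engulfing of graphs.) \emph{Let $G$ be a PL manifold without boundary of dimension at least $4$, and $O$ an open subset with $(G,O)$ $1$-connected. Let $P$ be a closed subpolyhedron of dimension at most $1$ with $P-O$ compact. Then $P\subset e(O)$ for some compactly supported PL homeomorphism $e$ of $G$} \cite[Theorem 3.1]{St}.
\end{itemize}

\section{Two elementary moves}

\noindent\textsc{Stretching.} Let $T$ be a finite subcomplex of a triangulated manifold and $\Lambda$ its $k$-skeleton. The \emph{dual skeleton} $\Gamma$ is spanned, in the barycentric subdivision of $T$, by the barycenters of the simplices of dimension greater than $k$. Its dimension is at most $\dim T-k-1$. \emph{Given a compact set in $T-\Lambda$ and a neighborhood of $\Gamma$ in $T$, there is a PL homeomorphism of the manifold that carries the first into the second, maps each simplex onto itself, and fixes each simplex disjoint from $T$.}

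To get it, subdivide the barycentric subdivision of the manifold by a derived subdivision near $\Lambda$ in two ways. Put the new vertices first very near $\Lambda$, then very near the faces opposite $\Lambda$, and take the simplicial isomorphism between the results.

\medskip\noindent\textsc{Pushing.} \emph{Let $C$ be a compact set in a PL manifold $S$, let $W$ be a neighborhood of $C$, and let $a<b<c<d$. There is a PL homeomorphism of $S\times\R$, compactly supported in $W\times[a,d]$, that moves points only upward along the lines $x\times\R$ and carries $C\times[b,d]$ into $C\times[c,d]$.}

Choose a PL function $u:S\to[b,c]$ equal to $c$ on $C$ and to $b$ off a compact subset of $W$. Triangulate $S$ so that $u$ is linear on simplices, and triangulate $S\times[a,b]$ and $S\times[b,d]$ without further vertices. Send each vertex $(v,b)$ to $(v,u(v))$, fix the other vertices, and extend linearly.

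\part{The double suspension is a sphere if polyhedra can be cleared}

As in \cite{Ed1}, we prove a more general statement.

\begin{theorem}\label{main}
Let $X$ be a cell-like set in a manifold $V$ without boundary, of dimension $m\geq4$. Then the quotient map $\pi:V\times S^1\to(V/X)\times S^1$ is a uniform limit of homeomorphisms.
\end{theorem}

Lifting these homeomorphisms gives the same statement with $\R$ in place of $S^1$.

\begin{proof}[Proof of the Double Suspension Theorem from Theorem \ref{main}]
For $n\leq2$, $H$ is a sphere. For $n\geq3$, let $X$ be a compact contractible manifold bounded by $H$, and attach an open collar to get $V$. Then $V/X$ is the open cone on $H$. The join $\Sigma^2H=H*S^1$ is covered by open copies of $H\times\R^2$ and $(V/X)\times S^1$. So it is a closed manifold, and (C) applies.
\end{proof}

By (B), $X$ has a compact PL manifold neighborhood. From now on $V$ denotes this neighborhood. Put
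\[
M=V\times S^1,\qquad Y=(V/X)\times S^1 .
\]
Fix metrics on $M$ and $V/X$, and give $Y$ the maximum metric. A \emph{move} is a PL homeomorphism of $M$ with compact support in $\inte M$. Let $\F$ be the set of maps $\pi g:M\to Y$, where $g$ is a move, with the uniform metric.

The \emph{fiber} of $f=\pi g$ at \emph{height} $t\in S^1$ is $f^{-1}(*,t)=g^{-1}(X\times t)$. All other point-inverses are single points. To \emph{apply} a move $h$ to $f$ is to pass to $fh^{-1}$, which replaces each fiber by its image under $h$. A fiber is \emph{$\eps$-large} if its diameter is at least $\eps$. A closed set is \emph{$\eps$-clear} for $f$ if it meets no $\eps$-large fiber of $f$. It \emph{can be cleared} if, for every $\eps>0$, the maps for which it is $\eps$-clear are dense in $\F$.

\begin{clearing}
Every subpolyhedron of $M$ of dimension at most $m$ can be cleared.
\end{clearing}

\begin{proof}[Proof of Theorem \ref{main} from the Clearing Proposition]
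Triangulate $M$ with mesh less than $\eps$. Fibers are connected and $\dim M=m+1$, so every $\eps$-large fiber meets the $m$-skeleton. Hence the maps with no $\eps$-large fiber are dense in $\F$.

Let $\overline\F$ be the closure of $\F$ in the complete space of maps $M\to Y$. The maps whose point-inverses all have diameter less than $\eps$ form an open subset of $\overline\F$, and we have just seen that it is dense. By Baire's theorem the injective maps are dense in $\overline\F$. Every member of $\overline\F$ is onto and agrees with $\pi$ on $\partial M$. The injective members are therefore homeomorphisms, and they extend by $\pi$ over the rest of the original manifold.
\end{proof}

Two observations prepare for the proof of the Proposition.

\medskip\noindent\textsc{Stability.} If $f_k\to f$ and $t_k\to t$, then any open set containing the fiber of $f$ at $t$ contains the fiber of $f_k$ at $t_k$ for large $k$, by compactness of $M$. So for a closed set $J\subset S^1$ and a family of open subsets of $M$, the condition
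\begin{center}
\emph{each fiber with height in $J$ lies in some member of the family}
\end{center}
is open in $\F$. For the same reason, the $\eps$-large fibers of a fixed $f$ have a compact union and a compact set of heights, and the heights of the fibers missing a given closed set form an open set.

\begin{lemma}[Balls]\label{balls}
Each open neighborhood $U\subset\inte V$ of a cell-like set $X$ contains an open neighborhood $U'$ with the following property. For every closed arc $J$ in an open arc $J'\subset S^1$, some PL $(m+1)$-ball in $U\times J'$ contains $U'\times J$ in its interior.
\end{lemma}

\begin{proof}
We check (D) for $X\times0\subset\inte V\times\R$. Let $U_1$ be a connected open neighborhood of $X$ that is null-homotopic in a given neighborhood $U_0$, and let $I=(-\delta,\delta)$. The set $(U_1\times I)-(X\times0)$ is the union of two open sets, obtained from $U_1\times I$ by deleting $X\times(-\delta,0]$ and $X\times[0,\delta)$. They deform onto the levels $U_1\times\{\pm\delta/2\}$, and their intersection $(U_1-X)\times I$ is connected. By van Kampen's theorem, loops in the union contract in $(U_0\times I)-(X\times0)$.

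So some PL ball in $U\times(-1,1)$ contains $X\times0$ in its interior, and hence contains some $U'\times[-\delta,\delta]$ in its interior. Now identify the pair $((-1,1),[-\delta,\delta])$ with $(J',J)$ by a PL homeomorphism.
\end{proof}

In particular, each fiber of $f\in\F$ lies in the interior of a PL ball whose $f$-image is as small as we please. Contracting the fiber within this ball changes $f$ very little. Therefore:
\begin{equation}\label{finite}
\text{\emph{the fibers at finitely many given heights can be made small by approximating $f$ in $\F$.}}
\end{equation}

\part{Polyhedra of dimension two can be cleared}

This part starts the induction. We first recall a standard way of thinning a cell-like set.

\begin{lemma}[Spines]\label{spines}
Each open neighborhood $U\subset\inte V$ of a cell-like set $X$ contains a compact polyhedron $K$ of dimension at most $m-2$ such that $X$ can be carried into any neighborhood of $K$ by a PL homeomorphism compactly supported in $U$.
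\end{lemma}

\begin{proof}
We may assume that $U$, and hence $U-X$, is connected. Choose a connected open neighborhood $U'$ that is null-homotopic in $U$. A path in $U$ with ends off $X$ can be cut into paths with ends off $X$, each missing $X$ or lying in $U'$. Each of the latter is homotopic in $U$, rel ends, to a path in the connected set $U'-X$. So $(U,U-X)$ is $1$-connected.

Triangulate $U$. By (E) we can carry $X$ off the $1$-skeleton. It then lies in a finite subcomplex $T$. Let $K$ be dual to the $1$-skeleton of $T$, and stretch.
\end{proof}

The image of $K$ under a PL homeomorphism compactly supported in $U$ has the same property, so $K$ may be put in general position.

\begin{proof}[Proof of the Clearing Proposition in dimensions at most $2$]
Let $D$ be the polyhedron. To treat $f=\pi g$ it suffices to treat $\pi$ and $g(D)$, since $g^{-1}$ is uniformly continuous. So, given $\eps,\eta>0$, we seek a move $h$ such that $\pi h^{-1}$ is within $\eta$ of $\pi$ and every $h(X\times t)$ meeting $D$ has diameter less than $\eps$. As $\eps$ and $\eta$ are arbitrary, we may first adjust $D$ by a move close to the identity.

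\smallskip\noindent\textbf{Step 1.} \emph{Separating the heights.}
Choose an open neighborhood $U\subset\inte V$ of $X$ whose image in $V/X$ has diameter less than $\eta$. Take $U'\subset U$ from Lemma \ref{balls}, and take $K_1\subset U'$ from Lemma \ref{spines} applied to $U'$. By general position we may assume that $D$ meets $K_1\times S^1$ in finitely many points $p_1,\dots,p_r$. After a slight adjustment in the $S^1$-direction, their $S^1$-coordinates $t_i$ are distinct. Choose
\begin{itemize}
\item disjoint open arcs $J_i'$ of length less than $\eta$, and closed arcs $J_i\subset J_i'$ with $t_i\in\inte J_i$;
\item interiors $E_i$ of PL balls, with $U'\times J_i\subset E_i\subset U\times J_i'$;
\item connected open neighborhoods $O_i$ of $p_i$, of diameter less than $\eps$, with $\cl O_i\subset U'\times\inte J_i$.
\end{itemize}
Then $K_1$ has an open neighborhood $U_1$, with closure in $U'$, such that
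\begin{equation}\label{separate}
D\cap(U_1\times S^1)\subset O_1\cup\dots\cup O_r .
\end{equation}
Let $k_1$ be a PL homeomorphism, compactly supported in $U'$, with $k_1(X)\subset U_1$.

\smallskip\noindent\textbf{Step 2.} \emph{Shrinking a spine while fixing $D$.}
Apply Lemma \ref{balls} to the cell-like set $k_1(X)\subset U_1$ to get $U_1'$. Then apply Lemma \ref{spines} to $k_1(X)\subset U_1'$ to get $K$. By general position we may assume that $K$ meets the projection of $D$ to $V$ in a finite set $A$.

\begin{claim}
For each $i$ there is a move $h_i$, supported in $E_i-D$, with $h_i(K\times J_i)\subset O_i$.
\end{claim}

Drop the index $i$, and write $J=[b,d]$. We expand $O$ over $K\times d$, then over the arcs $A\times J$, and finally push $K\times J$ into the result.

By \eqref{separate}, $U_1\times J''\subset E-D$ for a short open arc $J''$ about $d$. By the choice of $U_1'$, the set $K\times d$ therefore lies in the interior of a PL ball in $E-D$. Since $E-D$ is connected, there is a move $e_1$, supported in $E-D$, with $K\times d\subset e_1(O)$.

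Let $G=E-(D\cup(K\times d))$. We have removed a polyhedron of codimension at least $3$ from an open ball. So $G$ is simply connected, and $G\cap e_1(O)$ is nonempty and connected. The points removed from $A\times J$ all lie in $e_1(O)$, by \eqref{separate} and because $e_1$ fixes $D$. Hence the part of the graph $G\cap(A\times J)$ outside $e_1(O)$ is compact. Now (E) gives a move $e_2$, supported in $G$, such that
\[
O^*=e_2e_1(O)\supset(K\times d)\cup(A\times J).
\]

Choose an open neighborhood $W$ of $A$ in $V$, and $c\in(b,d)$, so that $O^*$ contains $W\times J$ and $K\times[c,d]$. The compact set $K-W$ misses the projection of $D$. Pushing therefore gives a move $\psi$, supported in $E-D$, that maps each segment $v\times J$ into itself and carries $(K-W)\times J$ into $K\times[c,d]$. Thus $\psi(K\times J)\subset O^*$, and $(e_2e_1)^{-1}\psi$ proves the Claim.

\smallskip\noindent\textbf{Step 3.} \emph{Assembling the moves.}
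Choose a neighborhood $U_2\subset U_1$ of $K$ with $h_i(U_2\times J_i)\subset O_i$ for all $i$. Let $k_2$ be a PL homeomorphism, compactly supported in $U_1'$, that carries $k_1(X)$ into $U_2$. Put
\[
h=h_1\cdots h_r\circ(k_2k_1\times\mathrm{id}).
\]
The $h_i$ are supported in the disjoint sets $E_i$. If $t\in J_i$, then $h(X\times t)\subset O_i$. If $t$ lies in no $J_i$, then $U_2\times t$ misses $D$ by \eqref{separate}; as every $h_i$ fixes $D$, the set $h(X\times t)$ misses $D$ too. Finally, $h$ is supported in $U\times S^1$ and changes $S^1$-coordinates by less than $\eta$. So $\pi h^{-1}$ is within $\eta$ of $\pi$.
\end{proof}

\part{Polyhedra of every positive codimension can be cleared}

This part completes the induction. Let $3\leq q\leq m$, and assume that all subpolyhedra of dimension less than $q$ can be cleared. Fix a subpolyhedron $A$ of dimension $q$, a map $f_0\in\F$, and $\eps,\eta>0$. We shall enclose the $\eps$-large fibers in balls and then drive them inward, away from $A$.

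Choose a finite set in $S^1$ whose complementary components are arcs of length less than $\eta$. By \eqref{finite} we may assume that the fibers of $f_0$ at these heights are not $\eps$-large. The heights of the $\eps$-large fibers then meet each complementary arc in a compact set. Write $f_0=\pi g$, apply Lemma \ref{balls} with $U$ small, and pull back by $g$. This gives disjoint PL balls $B_i\subset\inte M$ whose interiors contain all the $\eps$-large fibers, such that each $f_0(B_i)$ lies in an open set $Y_i$ of diameter less than $\eta$. Put $B=\bigcup B_i$ and $S=\partial B$.

Let $\U$ be the set of $f\in\F$ that carry each $B_i$ into $Y_i$ and are within $\eta$ of $f_0$ on $M-\inte B$. It is an open neighborhood of $f_0$, and its members are within $\eta$ of $f_0$ everywhere. Applying a move supported in $\inte B$ to a member of $\U$ gives another member. It suffices to make $A$ $\eps$-clear for some member of $\U$.

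Since $A$ is nowhere dense, each $\inte B_i$ contains a small PL ball missing $A$. By the PL annulus theorem, what is left of $B$ on removing the interiors of these balls is a collar $S\times[-1,2]$, with $S\times\{-1\}=\partial B$. Parametrize it so that the $\eps$-large fibers of $f_0$ miss $S\times[-1,0]$ and $A\cap B\subset S\times[-1,1]$. Let $p$ be the projection of the collar to $S$. Put $A'=p(A\cap B)$, a polyhedron of dimension at most $q$, and for $0\leq s\leq1$ put
\[
C_s=(M-\inte B)\ \cup\ (S\times[-1,0])\ \cup\ (A'\times[0,s]).
\]
Then $C_0$ is $\eps$-clear for $f_0$, and $A\subset C_1$.

\begin{advancing}
Let $0\leq s<s'\leq1$ and $s'<s''\leq2$. Suppose that each segment $x\times[s,s'']$, $x\in S$, has diameter less than $\eps/8$. If $C_s$ is $\eps$-clear for some $f\in\U$, then $C_{s'}$ is $\eps$-clear for some member of $\U$.
\end{advancing}

\begin{proof}[Proof of the Clearing Proposition from the Advancing Lemma]
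For $k$ large, apply the Lemma with $(s,s',s'')=(j/k,(j+1)/k,(j+2)/k)$, successively for $j=0,\dots,k-1$. This makes $C_1$, and hence $A$, $\eps$-clear for a member of $\U$, and completes the induction on $q$.
\end{proof}

The same $\eps$ appears in the hypothesis and the conclusion of the Lemma, so no error accumulates. We achieve this by holding fixed every fiber that is in danger of becoming $\eps$-large and is not being pushed out of the way.

\begin{proof}[Proof of the Advancing Lemma]
All approximations below are taken close enough to remain in $\U$.

\smallskip\noindent\textbf{Step 1.} \emph{Sorting the fibers.}
The heights of the $\eps$-large fibers form a compact subset of the open set of heights whose fibers miss $C_s$. So there is a closed set $J\subset S^1$, with finite frontier, such that the fibers over $J$ miss $C_s$ and the fibers over $\cl(S^1-J)$ are not $\eps$-large. Both conditions are open in $\F$. By \eqref{finite} we may keep them and also arrange that no fiber over the frontier of $J$ is $(\eps/2)$-large.

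The $(\eps/2)$-large fibers now fall into two disjoint compact sets, one over $J$ and one over $S^1-J$. Enclose these in open sets $\Omega$ and $\Omega'$, respectively, with
\[
\cl\Omega\cap(\cl\Omega'\cup C_s)=\emptyset .
\]
Then
\begin{equation}\label{sorted}
\text{\emph{each $(\eps/2)$-large fiber either lies in $\Omega$, or lies in $\Omega'$ and is not $\eps$-large.}}
\end{equation}
This too is an open condition. It says that each fiber lies in $\Omega$, in an open subset of $\Omega'$ of diameter less than $\eps$, or in an open set of diameter less than $\eps/2$.

\smallskip\noindent\textbf{Step 2.} \emph{Using the induction hypothesis.}
Let $T=A'\times[s,s']$, so that $C_{s'}=C_s\cup T$ and $\dim T\leq q+1$. Triangulate $M$ with $T$ as a subcomplex. Let $T_0$ consist of the simplices of $T$ that meet $\cl\Omega$, together with their faces. Take the mesh less than $\eps/8$, and so small that every simplex of $M$ meeting $T_0$ misses $\cl\Omega'\cup C_s$. Such a simplex lies in $\inte B$.

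Let $\Lambda$ be the $(q-1)$-skeleton of $T_0$. Its dual skeleton $\Gamma$ in $T_0$ has dimension at most $1$, so
\[
\Phi=p(\Gamma)\times[s,s'']
\]
has dimension at most $2$. \emph{Since $q\geq3$, the polyhedron $\Lambda\cup\Phi$ has dimension less than $q$.} We may therefore approximate $f$, keeping \eqref{sorted}, so that $\Lambda\cup\Phi$ is $(\eps/2)$-clear.

For this new $f$, let $Z$ and $Z'$ be the unions of the $(\eps/2)$-large fibers lying in $\Omega$ and in $\Omega'$. These sets are compact, $Z$ misses $\Lambda$, and $Z'$ misses $\Phi$. Choose an open neighborhood $W$ of $p(\Gamma)$ in $S$ such that $W\times[s,s'']$ misses $Z'$.

\smallskip\noindent\textbf{Step 3.} \emph{A stretch and a push.}
The compact set $Z\cap T$ lies in $T_0-\Lambda$. Stretching gives a move $\theta$ that preserves every simplex and satisfies
\[
\theta(Z)\cap T=\theta(Z\cap T)\subset W\times[s,s'] .
\]
It is supported in the simplices meeting $T_0$, so it fixes $Z'$ and $C_s$. In particular $\theta(Z)$ misses $C_s$, and the compact set $\theta(Z)\cap T$ lies in $W\times(s,s']$.

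Pushing now gives a move $\psi$, supported in $W\times[s,s'']$, that moves points only upward along the collar lines and carries $\theta(Z)\cap T$ above the level $s'$. It also fixes $Z'$ and $C_s$. It brings no new point into $T$, because it fixes the level $s$ and moves points upward. Hence $\psi\theta(Z)$ misses $C_s\cup T=C_{s'}$.

Apply $\psi\theta$ to $f$. This move is supported in $\inte B$, so the result lies in $\U$. It displaces each point by less than $\eps/8+\eps/8=\eps/4$. There are three kinds of fibers:
\begin{itemize}
\item those in $Z$ now miss $C_{s'}$;
\item those in $Z'$ have not moved, and by \eqref{sorted} are not $\eps$-large;
\item the rest had diameter less than $\eps/2$, and now have diameter less than $\eps/2+2(\eps/4)=\eps$.
\end{itemize}
So $C_{s'}$ is $\eps$-clear.
\end{proof}

This establishes the Clearing Proposition, and with it Theorem \ref{main} and the Double Suspension Theorem. The four principal results of \cite{Ed1} are immediate consequences.

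\end{document}
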